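# Free Burnside groups of large odd exponent have the Haagerup property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for all sufficiently large odd $n$ the free Burnside group $B(m,n)$ acts properly by affine isometries on a Hilbert space. In particular, free Burnside groups of large prime exponent do not have property (T). This settles the large exponents left open by Osajda's cubization theorem.

## 1. Introduction

Let $B(m,n)=F_m/F_m^n$, with $m\ge2$. This group is infinite for all large $n$ [NA, I, Ly]. Shalom conjectured that it has Kazhdan's property (T) [Sh].

**Previous results.** Osajda [O] proved that if $B(m,n)$ is infinite and $k\ge2$, then $B(m,kn)$ acts with unbounded orbits on a CAT(0) cube complex, and so fails (T). Pichot's appendix to [O] gives a similar result using wreath products. Both arguments require a composite exponent, and neither gives a proper action. The case of large prime exponent is recorded as open in 2026 by Donoso-Echenique and Silva [DS].

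A countable group has the *Haagerup property* if it has a metrically proper affine isometric action on a Hilbert space [CCJJV]. Infinite finitely generated torsion groups with this property are known: there are Grigorchuk's amenable groups, and a non-amenable example announced by Coulon and Guirardel [C3]. I know of no earlier example of finite exponent.

**Theorem A.** There is $n_0$ such that $B(m,n)$ has the Haagerup property for every $m\ge2$ and every odd $n\ge n_0$.

**Corollary B.** Let $m\ge2$.

1. For every sufficiently large integer $n$, prime or not, $B(m,n)$ fails property (T).
2. For odd $n\ge n_0$, no infinite subgroup of $B(m,n)$ has property (T), or even relative property (T) in $B(m,n)$.
3. For odd $n\ge n_0$, $B(m,n)$ embeds coarsely in Hilbert space and satisfies the Baum–Connes conjecture with coefficients.

Part 1 follows from Theorem A for odd $n$ and from [O] for even $n$. Parts 2 and 3 are standard consequences of the Haagerup property [CCJJV, HK]. We do not obtain cubical actions for prime exponent, nor the Haagerup property for even exponent.

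**Method.** The group $B(m,n)$ is a limit of iterated small cancellation quotients $G_k$ of $F_m$. We start from Haagerup's action of $F_m$ [Ha] and turn an affine action of $G_k$ into one of $G_{k+1}$. For each new relator $w^n$, we alter the isometry $w$ far out along its axis so that it has order $n$ (§5). Alterations for different axes take place in orthogonal subspaces, so they can be combined (§6). The locality properties that make this possible pass to the quotient with no loss in the constants (§7).

## 2. The geometric input

We use the construction of Delzant and Gromov [DG] in Coulon's form [C1]. See also [CS, Theorem 9.4, Proposition 10.1 and its proof]. There the rescaling factor $\lambda$ depends on an auxiliary integer $n_1$ and tends to $0$ as $n_1\to\infty$, while the exponent is any odd $n\ge n_1$.

**Theorem 2.1 (Delzant–Gromov, Coulon).** There are absolute constants $\delta_1$, $A$ and $\rho\ge10^{20}\delta_1$ with the following property. For arbitrarily small $\lambda\in(0,1)$ there are $\ell_0>0$ and $n_1$ such that, for odd $n\ge n_1$, the group $B(m,n)$ is the direct limit of a sequence $F_m=G_0\to G_1\to\cdots$ as follows.

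(a) $G_k$ acts properly and cocompactly on a proper geodesic $\delta_1$-hyperbolic space $X_k$. The space $X_0$ is the Cayley tree, with edges of length at most $A$.

(b) $G_{k+1}=G_k/K_k$, where $K_k$ is generated by elements $w^n$. Here $\langle w\rangle$ ranges over a conjugation-invariant family of maximal elementary subgroups, all infinite cyclic. The stable translation lengths $\ell(w)$ lie in $[\ell_0,A]$. The $5\delta_1$-neighbourhoods of the axes of distinct members meet in diameter at most $A$.

(c) $X_{k+1}=\dot X_k/K_k$. The space $\dot X_k$ is a $\delta_1$-hyperbolic length space, obtained from the rescaled space $\lambda X_k$ by attaching a cone of radius $\rho$ over the cylinder of each $\langle w\rangle$.

(d) The stabilizer in $K_k$ of the apex of $\langle w\rangle$ is $\langle w^n\rangle$. A nontrivial element of $K_k$ moves a point at distance $r$ from the set of apices by at least $\min\{2r,\rho/5\}$.

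The cylinder $Y$ is a $w$-invariant set within $O(\delta_1)$ of the axis, whose length metric $d_Y$ is within $8\delta_1$ of the ambient metric. The cone is $Y\times[0,\rho]/Y\times\{0\}$, with
$$\cosh d\big((y,r),(y',r')\big)=\cosh r\cosh r'-\sinh r\sinh r'\cos\min\{\pi,d_Y(y,y')/\sinh\rho\}.$$
For $r,r'>0$, this distance equals $r+r'$ exactly when $d_Y(y,y')\ge\pi\sinh\rho$. Points of $\lambda X_k$ at distance at most $\rho$ in $\dot X_k$ are at distance at most $\pi\sinh\rho$ in $\lambda X_k$.

We need one consequence. Closely related statements appear in [C2].

**Lemma 2.2.** There is an absolute constant $C_0$ such that the following holds when $n$ is large in terms of $\lambda$. Suppose that the projections of $x,z\in X_k$ to the axis of each $w$ are at most $0.9\,n\ell(w)$ apart. Then the image of $[x,z]$ in $X_{k+1}$ lies within $C_0$ of any geodesic with the same endpoints.

*Proof.* Write $X=\lambda X_k$, with metric $d$, and write $\dot d$ for the metric of $\dot X_k$. The letter $C$ denotes absolute constants.

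Consider a path of length $l$ in $\dot X_k$ with endpoints in $X$. We can mark at most $C(l+1)$ of its points in $X$, including the endpoints, so that consecutive marks either are at $d$-distance at most $C$, or bound an excursion of length at least $\rho/2$ into one cone. An $X$-geodesic between consecutive marks has $\dot d$-diameter at most $C$. By bisection and thin triangles in $X$, an $X$-geodesic between the endpoints lies within $\dot d$-distance $C\log(l+2)$ of the path.

Let $c$ be a path from $x$ to $z$ of length at most $\dot d(x,z)+\delta_1$. Choose $y\in[x,z]$ maximizing $D=\dot d(y,c)$. On each side of $y$ take a point of $[x,z]$ at $\dot d$-distance $2D$ from $y$, or the endpoint if there is none. Joining these two points through $c$ gives a path of length at most $8D+5\delta_1$ that stays $D-\delta_1$ away from $y$. The logarithmic bound gives $D\le D_0$, an absolute constant. The same bound applies to subpaths of $c$ with endpoints in $X$.

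By stability of local quasi-geodesics, it now suffices to show that $c$ projects to a $(\rho/100)$-local $(1,3\delta_1)$-quasi-geodesic. Otherwise there are points $a,b$, in this order on $c$, and $\gamma\in K_k$ with
$$\dot d(a,\gamma b)+2\delta_1<\dot d(a,b)\le\rho/100.$$
By (d), $a$ and $b$ lie within $\rho/50$ of an apex $v$, and $\gamma$ is a nontrivial power of the corresponding $w^n$. Write $a=(y,r)$ and $b=(y',r')$. The inequality gives $r,r'>\delta_1$ and $d(y,\gamma y')<\pi\sinh\rho$. Thus $d(y,y')\ge\lambda n\ell(w)-C$, and so $\dot d(a,b)=r+r'$. We may therefore reroute $c$ radially through $v$ between $a$ and $b$ without lengthening it.

Let $e$ be the last point of $c$ in $X$ before $a$. The subpath from $e$ to $a$ has length at most $\rho-r+\delta_1<\rho+r$, so $d(e,y)\le C$.

A point at length $t$ before $e$ is at distance at least $\rho+t-\delta_1$ from $v$. Let $x'$ be the last point of $c$ in $X$ at length at least $D_0+1000\delta_1$ before $e$, or $x$ if there is none. If $x'\neq x$, then $[x,x']$ stays $100\delta_1$ away from the axis of $w$, so it has bounded projection to that axis. The subpath from $x'$ to $e$ has bounded length and makes no excursion of length $\ge\rho/2$ into the cone of $v$. Using its marks and (b), we see that $x'$ and $e$ also have projections at most $C$ apart.

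Thus $x$ projects within $C$ of $y$. Likewise $z$ projects within $C$ of $y'$. These projections are at least $\lambda n\ell(w)-C$ apart in $\lambda X_k$, which contradicts the hypothesis for large $n$. ∎

### Constants and steps

We choose constants in this order:

- a small $\delta>0$;
- a large integer $L\ge1000$, and $\Theta=20L$;
- $\lambda\le1/(1000L)$;
- a large $T_0$, and finally $n_0$.

We write $a\approx b$ for $|a-b|=O(\delta)$, and $a\lesssim b$ for $a\le b+O(\delta)$. The implied constants are absolute, and $\delta$ is chosen so that all these errors are below $1/100$.

Rescale all the $X_k$ by one small common factor. Then each passage $(G,X)\to(\bar G,\bar X)$ from level $k$ to level $k+1$ is a *step*, meaning that the following hold.

**(G1)** $X$ and $\bar X$ are geodesic and $\delta$-hyperbolic. There is an equivariant $\lambda$-Lipschitz map $x\mapsto\bar x$ with $\delta$-dense image.

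**(G2)** There is a $G$-set $V$ of *axes*, with $\operatorname{Stab}(v)=\langle w_v\rangle$ and $w_{gv}=gw_vg^{-1}$. Each $w_v$ has stable length $0<\ell_v\le\delta$, and $T_v:=n\ell_v\ge T_0$. We have $\bar G=G/K$, where $K=\langle w_v^n:v\in V\rangle$.

**(G3)** Let $\alpha_v$ be a geodesic line from the repelling to the attracting point of $w_v$. Its image in $\bar X$, and its projection to $\alpha_u$ for $u\ne v$, have diameter at most $\delta$.

**(G4)** If the projections of $x,z$ to every $\alpha_v$ are at most $0.9T_v$ apart, then the image of $[x,z]$ lies within $\delta$ of $[\bar x,\bar z]$.

We write $(x|z)_y$ for the Gromov product and $B(y,r)$ for closed balls. We freely use the following standard facts, all valid up to $O(\delta)$.

- Projection to a geodesic $\alpha$ is $1$-Lipschitz, and is monotone along any other geodesic.
- If the projections of $x,z$ to $\alpha$ are at least $1/20$ apart, then $[x,z]$ follows $\alpha$ between these projections.
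- The geodesics $[y,x]$ and $[y,z]$ travel together for time $(x|z)_y\approx d(y,[x,z])$.

## 3. Localized actions

Let $\mathbb A$ be a separable real affine Hilbert space. For a closed affine subspace $C$, write $\vec C$ for its direction and $P_C$ for the orthogonal projection onto $\vec C$. Put $\varepsilon=1/100$.

A triple $(E,E';C)$ of nonempty closed affine subspaces is **$M$-separated** if:

**(S1)** $|\langle\xi,\xi'\rangle|\le\varepsilon\min\{\|P_C\xi\|\|\xi'\|,\ \|\xi\|\|P_C\xi'\|\}$ for all $\xi\in\vec E$ and $\xi'\in\vec E'$;

**(S2)** $d(p,C)\le5\,(d(p,E)+d(p,E'))$ for all $p\in\mathbb A$;

**(S3)** $d(E,E')\ge M$.

These conditions persist when $E,E'$ shrink or $C$ grows.

**Definition.** A *localized action of size $M>0$* of $G$ over $X$ is an affine isometric action on $\mathbb A$, together with closed affine subspaces $E(A)$ for $A\subset X$. The assignment $A\mapsto E(A)$ is monotone and equivariant, $E(A)$ is empty exactly when $A$ is, and:

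**(L1)** If $A\cup A'=X$, with both sets nonempty, then the normal spaces of $E(A)$ and $E(A')$ are orthogonal.

**(L2)** Let $y$ be the midpoint of a geodesic $[x,x']$ of length $2$. Put $A=\{z:(z|x)_y\ge\frac12\}$ and $A'=\{z:(z|x')_y\ge\frac12\}$. Then $(E(A),E(A');E(B(y,1)))$ is $M$-separated.

By (L1), $E(X)=\mathbb A$. Let $\mathcal F(U)$ be the space of continuous affine functions vanishing on $E(X\setminus U)$. By (L1), if $U\cap U'=\emptyset$, then functions in $\mathcal F(U)$ and $\mathcal F(U')$ have orthogonal gradients.

Isometries of $\mathbb A$ are understood to be surjective, and they act on functions by $Zf=f\circ Z^{-1}$. We say that $Z$ is *supported on* $U\ne X$ if it fixes $E(X\setminus U)$ pointwise.

**Lemma 3.1.**

(a) An isometry supported on $U'$ fixes $\mathcal F(U)$ pointwise if $U\cap U'=\emptyset$. It preserves $\mathcal F(U)$ if $U'\subset U$.

(b) Isometries supported on pairwise disjoint sets, whose union misses a point, commute. They have a well-defined, possibly infinite, product supported on the union.

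(c) For $t:X\to\mathbb R$ put $E_I=E(t^{-1}I)$. If $a_1<b_1\le a_2<\dots<b_k$ and the subspaces below are nonempty, then
$$d(E_{\le a_1},E_{\ge b_k})^2\ge\sum_i d(E_{\le a_i},E_{\ge b_i})^2.$$

(d) Suppose that $\|P_EP_{E'}\|\le\varepsilon$. A vector at distances $r,r'$ from $\vec E,\vec E'$ has norm at most $\frac32(r+r')$.

*Proof.* (a) For the first claim, $Zp-p$ is always normal to $E(X\setminus U')$, so (L1) applies. For the second, $Z$ fixes $E(X\setminus U)$ pointwise.

(b) Put the origin in $E(\{x\})$, where $x$ is the missed point. The isometries become orthogonal operators acting on mutually orthogonal subspaces. Take their direct sum.

(c) Let $\nu_i$ be the component of a difference vector from $E_{\le a_i}$ to $E_{\ge b_i}$ that is normal to both subspaces. Its norm is their distance. The $\nu_i$ are mutually orthogonal by (L1). Every difference vector $\zeta$ from $E_{\le a_1}$ to $E_{\ge b_k}$ satisfies $\langle\zeta,\nu_i\rangle=\|\nu_i\|^2$. Apply Bessel's inequality.

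(d) The two projections $\xi,\xi'$ of the vector satisfy $(1-\varepsilon^2)\|\xi\|^2\le\|\xi-\xi'\|^2\le(r+r')^2$. Its squared norm is $\|\xi\|^2+r^2$. ∎

Sections 4–7 prove the following.

**Proposition 3.2.** Let $(G,X)\to(\bar G,\bar X)$ be a step. Suppose that $G$ has a localized action of size $M$ over $X$, and let $o\in X$ and $p\in E(\{o\})$. Then $\bar G$ has a localized action of size $2M$ over $\bar X$, with a point $\bar p\in\bar E(\{\bar o\})$, such that:

(i) if $d(o,go)\le2$, then $\|\bar g\bar p-\bar p\|=\|gp-p\|$;

(ii) if every preimage $g$ of $\bar g$ has $d(o,go)>2$, then $\|\bar g\bar p-\bar p\|\ge M$.

*Proof of Theorem A from Proposition 3.2.* The tree $X_0$ has edges of length at most $\delta$. Orient them, fix a vertex $o_0$, and let $\mathbb A=\ell^2(\text{edges})$. Send $x\in X_0$ to the signed indicator $b(x)$ of $[o_0,x]$, interpolating linearly on edges. The usual affine action of $F_m$ makes $b$ equivariant. For $x\in A$, put
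$$E(A)=b(x)+\ell^2(\text{edges meeting the convex hull of }A).$$
This does not depend on $x$.

Condition (L1) holds because every edge meets $A$ or $A'$. In (L2), the sets $A,A'$ are subtrees at distance $1$. No edge meets both, which gives (S1). Some edge between them meets neither, which gives (S3) with $M=1$. An edge missing $B(y,1)$ misses $A$ or $A'$, and its coordinate is then constantly equal to that of $b(y)$ on $E(A)$ or on $E(A')$. This gives (S2).

By induction, $G_k$ has a localized action of size $2^k$ over $X_k$, with points $p_k\in E(\{o_k\})$, where $o_k$ is the image of $o_0$. For $g\in F_m$ put $\psi_k(g)=\|gp_k-p_k\|^2$. Since $d(o_k,go_k)\to0$, part (i) shows that $\psi_k(g)$ is eventually constant. The limit $\psi$ is conditionally negative definite and descends to $B(m,n)$.

For $g\in B(m,n)$, let $k(g)$ be the least $k$ such that some preimage of $g$ in $G_k$ moves $o_k$ by at most $2$. By properness of the action on $X_k$, each value of $k(g)$ is taken only finitely often. If $k(g)\ge1$, then (i) and (ii) give $\psi(g)\ge4^{k(g)-1}$. So $\psi$ is proper, which is equivalent to the Haagerup property [CCJJV]. ∎

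From now on we fix a step and a localized action of size $M$.

## 4. Coordinates along the axes

Put $\Lambda_v=\ell_v\mathbb Z$. Choose one $v$ in each orbit, and let $\pi^0(x)$ be the parameter of a point of $\alpha_v$ nearest to $x$. Then $\pi^0(w_v^jx)\approx\pi^0(x)+j\ell_v$, uniformly in $j$. Hence
$$\pi_v(x)=\sup_j\big(\pi^0(w_v^jx)-j\ell_v\big)$$
satisfies $\pi_v\approx\pi^0$ and $\pi_v(w_vx)=\pi_v(x)+\ell_v$. Put $y_v(j\ell_v)=w_v^j\alpha_v(0)$ and $Y_v=y_v(\Lambda_v)$. The set $Y_v$ is at Hausdorff distance $O(\delta)$ from $\alpha_v$.

Translate these choices to the other axes. Each $g\in G$ then carries the coordinate of $v$ to that of $gv$, up to a shift in $\Lambda_v$. Equivariance is understood in this sense.

For $u\ne v$, put $\pi_v(u)=\inf\pi_v(Y_u)$. By (G3) we have the usual Behrstock inequality (see [BBF]): for $x\in X\sqcup(V\setminus\{u,v\})$,
$$\min\{|\pi_u(x)-\pi_u(v)|,\ |\pi_v(x)-\pi_v(u)|\}=O(\delta).$$
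We need an exact version. The idea of perturbing projections to obtain one comes from [BBF, BBFS].

**Lemma 4.1.** There are equivariant functions $t_v:X\sqcup(V\setminus\{v\})\to\Lambda_v$, with $t_v\approx\pi_v$, such that for $u\ne v$ and $x\neq u,v$,
$$|t_u(x)-t_u(v)|>1\ \Longrightarrow\ t_v(x)=t_v(u).\tag{4.1}$$

*Proof.* Fix $v$, and write $D_u(x)=|\pi_u(x)-\pi_u(v)|$. Form a graph on $X\sqcup(V\setminus\{v\})$ by joining an axis $u$ to $x$ whenever $D_u(x)>1/2$. Note that if $D_u(u')>1/8$, then $\alpha_{u'}$ is farther from $\alpha_v$ than $\alpha_u$ is. Indeed, geodesics from $\alpha_v$ to $\alpha_{u'}$ follow $\alpha_u$ on the way.

We claim that every finite connected subgraph containing an axis has a *root*: an axis $u$ with $D_u(x)>1/4$ for all its other vertices $x$. We use induction on the size. Choose an axis $u$ of the subgraph nearest to $v$, and let $\Gamma$ be a component left after deleting $u$. By the choice of $u$, some $x\in\Gamma$ has $D_u(x)>1/2$.

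If $\Gamma\neq\{x\}$, then $\Gamma$ has a root $u'$, and $D_{u'}(u)\le1/8$. For all other $x'\in\Gamma$ we get $|\pi_{u'}(x')-\pi_{u'}(u)|>1/8$, and hence $\pi_u(x')\approx\pi_u(u')$. So $D_u>1/4$ throughout $\Gamma$, proving the claim.

If $u$ is a root, then $\pi_v\approx\pi_v(u)$ on the subgraph. Thus $\pi_v$ has oscillation $O(\delta)$ on each component of the whole graph. Define $t_v(x)$ to be the infimum of $\pi_v$ on the component of $x$, rounded down to $\Lambda_v$. ∎

The $G$-set of *base points* is
$$\mathcal B=X\sqcup\{(v,s):v\in V,\ s\in\Lambda_v\}.$$
For $a=(v,s)$, put $\hat a=y_v(s)$, $t_v(a)=s$, and $t_u(a)=t_u(v)$ for $u\ne v$. For $a\in X$, put $\hat a=a$. Then $t_v(a)\approx t_v(\hat a)$, and (4.1) holds for all $x\in\mathcal B$. Write $d_v(a,b)=|t_v(a)-t_v(b)|$.

Define
$$S_v(s,r)=\{x\in X:|t_v(x)-s|>r\},\qquad O_v(s)=\{x\in X:|t_v(x)-s|\le1,\ d(x,Y_v)>2\}.$$
By (4.1) and the Lipschitz property of projections, for $u\ne v$,
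$$S_u(t_u(v),5/2)\subset\{x:t_v(x)=t_v(u),\ d(x,Y_v)>2\}.\tag{4.2}$$

## 5. Closing up one axis

Fix $v$ and drop it from the notation. For an interval $I$, put $E_I=E(t^{-1}I)$, with direction $H_I$ and projection $P_I$. For $s\in\Lambda$, put
$$C_s=E(B(y(s),1))\subset E_{[s-2,s+2]},\qquad W_s=E_{[s-3,s+3]}.$$
By (L2), the triple $(E_{\le s-1},E_{\ge s+1};C_s)$ is $M$-separated.

**Proposition 5.1.** If $L$ and then $T_0$ are large enough, there are isometries $Z(s',s)$ of $\mathbb A$, for $s,s'\in\Lambda$, with the following properties.

**(Z1)** $Z(s'',s')Z(s',s)=Z(s'',s)$, $\ wZ(s',s)w^{-1}=Z(s'+\ell,s+\ell)$, and $(Z(0,\ell)w)^n=1$.

**(Z2)** If $|s-s'|\le2L$, then $Z(s',s)$ is supported on $S(s,18L)$.

Moreover, whenever $L/2\le|s-s'|\le0.7T$:

**(Z3)** $Z(s',s)\mathcal F(O(s))\subset\mathcal F(S(s',3))$.

**(Z4)** $(W_s,Z(s,s')W_{s'};C)$ is $2M$-separated, where $C$ is the closed affine span of all $Z(s,r)C_r$ with $r\in\Lambda$.

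*Proof.* We change the inner product three times. The first change gives it finite range, the second makes it periodic, and the third removes the translation part of $w^n$. The letter $c$ denotes absolute constants. In particular, they do not depend on $L$, $\ell$, $n$ or $M$.

**Step 0: decay.** Let $\xi\in H_{\le a}$. By (S1), $P_{\ge a+3}\xi$ has norm at most $\varepsilon\|\xi\|$. It lies in $H_{\le a+3}$, because $H_{\ge a+3}^\perp\subset H_{\le a+3}$ by (L1). Iterating gives
$$\|P_IP_{I'}\|\le\varepsilon^{\lfloor d(I,I')/3\rfloor}.\tag{5.1}$$
Choose $h\in\Lambda\cap[2,3]$, and put $\sigma=4h=\kappa\ell$. Let $J_i=[(i-\frac12)\sigma,(i+\frac12)\sigma]$. By (5.1) and Schur's test,
$$\sum_i\|P_{J_i}\xi\|^2\le4\|\xi\|^2\quad\text{for all }\xi.\tag{5.2}$$

**Step 1: a local operator that carries the correlation across $J_0$.** Put $H_-=H_{\le-2h}$ and $H_+=H_{\ge2h}$. Let $Q$ be the projection onto the closure of $\vec C_{-h}+\vec C_h$, which lies in $H_{J_0}$.

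For $\xi\in H_-$ and $\eta\in H_+$, put $a=\|P_{C_{-h}}\xi\|$ and $b=\|P_{C_h}\eta\|$. By (S1), we have $\|P_{C_h}\xi\|\le\varepsilon a$ and $\|P_{C_{-h}}\eta\|\le\varepsilon b$. Therefore
$$\max\{a,b\}\le\|Q(\xi+\eta)\|/(1-\varepsilon).$$
The vector $P_{\le0}\eta$ lies in $H_{\ge0}$ and has norm at most $\varepsilon b$. So $|\langle\xi,\eta\rangle|=|\langle\xi,P_{\le0}\eta\rangle|\le\varepsilon^2ab$.

It follows that
$$\big(Q(\xi_1+\eta_1),\,Q(\xi_2+\eta_2)\big)\mapsto\langle\xi_1,\eta_2\rangle$$
is a well-defined bilinear form of norm at most $2\varepsilon^2$ on $Q(H_-+H_+)$. Extend it by continuity, and by zero on the orthogonal complement. We obtain an operator $R=QRQ$ with
$$\|R\|\le2\varepsilon^2,\qquad RH_-=0,\qquad R^*H_+=0,\qquad\langle\xi,R\eta\rangle=\langle\xi,\eta\rangle\quad(\xi\in H_-,\ \eta\in H_+).\tag{5.3}$$
Let $R_i,Q_i$ be the conjugates of $R,Q$ by $w^{\kappa i}$. Here $w$ acts on vectors by its linear part.

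**Step 2: finite range.** Define
$$\Gamma_0=\sum_{i\in\mathbb Z}(R_{i+1}-R_i)R_{i+\Theta}.$$
By (5.2), the series converges weakly, and
$$|\langle\xi,\Gamma_0\eta\rangle|\le8\varepsilon^4\Big(\sum\|Q_i\xi\|^2\Big)^{1/2}\Big(\sum\|Q_i\eta\|^2\Big)^{1/2}\le32\varepsilon^4\|\xi\|\|\eta\|.\tag{5.4}$$

Let $\xi\in H_I$ and $\eta\in H_{I'}$, with $I,I'$ compact. By (5.3), $\langle\xi,R_iR_j\eta\rangle$ vanishes unless $\min I<\max J_i$ and $\max I'>\min J_j$. Thus
$$\langle\xi,\Gamma_0\eta\rangle=0\quad\text{if }\max I'-\min I\le(\Theta-2)\sigma.$$

Suppose instead that $\min I'-\max I\ge(\Theta+1)\sigma$. Let $i_0$ be least with $\max I\le\min J_{i_0}$. For $i\ge i_0$, (5.3) gives
$$\langle\xi,R_{i+1}R_{i+\Theta}\eta\rangle=\langle\xi,R_{i+\Theta}\eta\rangle=\langle\xi,R_iR_{i+\Theta}\eta\rangle,$$
so the $i$-th term vanishes. For $i<i_0$, the interval $I'$ lies to the right of $J_{i+\Theta}$, so the $i$-th term is $\langle\xi,(R_{i+1}-R_i)\eta\rangle$. Since $R_i^*\xi=0$ for $i\ll0$, the sum telescopes:
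$$\langle\xi,\Gamma_0\eta\rangle=\langle\xi,R_{i_0}\eta\rangle=\langle\xi,\eta\rangle.$$

Let $\Gamma$ be the average of $w^j\Gamma_0w^{-j}$ over $0\le j<\kappa$, and put
$$q_1(\xi,\eta)=\langle\xi,(1-\Gamma-\Gamma^*)\eta\rangle.$$
This symmetric form is $w$-invariant, and $q_1(\xi,\xi)\ge\frac12\|\xi\|^2$. It has four further properties.

**(a)** It agrees with the inner product on $H_I$ if $|I|\le2\Theta$. It vanishes on $H_I\times H_{I'}$ if $d(I,I')\ge13\Theta$. This follows from the two computations above, since $8\le\sigma\le12$.

**(b)** If $\xi$ is orthogonal to every $\vec C_s$, then $q_1(\xi,\cdot)=\langle\xi,\cdot\rangle$. This follows from $R=QRQ$.

**(c)** Let $I$ and the $I_i$ be intervals of length at most $20$, where the left endpoints of the $I_i$ are $1$-separated. If $\xi\in H_I$, $\eta_i\in H_{I_i}$ and $\|\eta_i\|\le1$, then $\sum_i|q_1(\xi,\eta_i)|\le c\|\xi\|$.

For the original inner product this follows from (5.1). Also by (5.1), $\Gamma\xi$ and $\Gamma^*\xi$ are sums of vectors of total norm at most $c\|\xi\|$, each lying in some $H_J$ with $|J|=\sigma$. Apply the same estimate to these vectors.

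**(d)** For $\xi\in\vec W_s$, let $|\xi|_s$ be the norm of its projection to the direction of the closed affine span of the $C_r$ with $|r-s|\le100$. Then
$$\|P_{\ge s+10}\xi\|,\ \|P_{\le s-10}\xi\|\le\varepsilon^2|\xi|_s,\qquad|q_1(\xi,\eta)-\langle\xi,\eta\rangle|\le\varepsilon^2|\xi|_s\|\eta\|\quad\text{for all }\eta.$$

The first bounds follow by applying (S1) twice, as in Step 0. Now use (5.2) separately for the $J_i$ contained in $[s-100,s+100]$ and for the remaining ones on either side. This gives $\sum\|Q_i\xi\|^2\le5|\xi|_s^2$, and the same holds for the conjugates of the $Q_i$ by $w^j$. The last bound then follows from (5.4).

**Step 3: an orbit of controlled speed.** Put $D=d(E_{\le-\sigma},E_{\ge\sigma})\ge M$. By Lemma 3.1(c), for $a<b$,
$$d(E_{\le a},E_{\ge b})^2\ge\Big(\frac{b-a}{2\sigma}-2\Big)D^2.\tag{5.5}$$
By (S2), there is $p_0\in C_0$ within $cD$ of both $E_{\le-\sigma}$ and $E_{\ge\sigma}$. Put $p_s=w^{s/\ell}p_0\in C_s$. For $0\le s\le\sigma$, the vector $p_s-p_0$ is within $cD$ of both $H_{\le0}$ and $H_{\ge\sigma}$. Lemma 3.1(d) gives
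$$\|p_s-p_r\|\le cD\qquad(|s-r|\le\sigma).\tag{5.6}$$

Let $\beta=p_\sigma-p_0$ and $\tau=\sum_{i\in\mathbb Z}q_1(\beta,w^i\beta)$. The sum is finite by (a). Let $p_*$ be the barycentre of $p_0,p_\ell,\dots,p_{\sigma-\ell}$. Then
$$\beta^{(N)}:=\sum_{0\le i<N}w^i\beta=\kappa(w^Np_*-p_*).$$
So (5.5) gives
$$\tau=\lim_{N\to\infty}q_1(\beta^{(N)},\beta^{(N)})/N\ge\kappa D^2/4.\tag{5.7}$$

**Step 4: periodization and removal of the translation.** Let $\mathbb A_c=\bigcup_rE_{[-r,r]}$, with direction $H_c$. On $H_c$ put
$$q_2(\xi,\eta)=\sum_{k\in\mathbb Z}q_1(\xi,w^{nk}\eta).$$
This sum is finite. The form is positive semidefinite, since $q_2(\xi,\xi)=\lim_N q_1(\xi_N,\xi_N)/N$ for $\xi_N=\sum_{0\le k<N}w^{nk}\xi$. On the Hausdorff completion $\mathcal H_2$, the operator $w$ satisfies $w^n=1$.

Let $\beta_i\in\mathcal H_2$ be the class of $w^i\beta$, for $i\in\mathbb Z/n$. Put $\Sigma(\xi)=\sum_{i\in\mathbb Z/n}|q_2(\xi,\beta_i)|$. Apply (c) to the vectors $w^j\beta$, $j\in\mathbb Z$, one residue class modulo $\kappa$ at a time. This gives
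$$\Sigma(\xi)\le c\kappa D\|\xi\|\qquad(\xi\in H_I,\ |I|\le20).\tag{5.8}$$

Define $\mathsf B:\mathbb R^{\mathbb Z/n}\to\mathcal H_2$ by $\mathsf Be_i=\beta_i$. Then $\mathsf B^*\mathsf B\mathbf 1=\tau\mathbf 1$, and $\|\mathsf B\|^2\le\Sigma(\beta)\le c\tau$. Let $\Omega\subset\mathbb Z/n$ consist of the residues at distance more than $30\Theta/\ell$ from $0$. Let $\mathsf A$ be convolution by $1_\Omega$, and put
$$\Phi=\frac{\mathsf B\mathsf A\mathsf B^*}{\tau|\Omega|}.$$
This operator is self-adjoint and commutes with $w$. On the $w$-invariant vectors it is the orthogonal projection onto the line spanned by $\sum_i\beta_i$. On functions of sum zero, $\mathsf A$ has norm at most $n-|\Omega|$. Since $(n-|\Omega|)/n\le61\Theta/T$, we have $\|\Phi\|\le\frac12$ on the orthogonal complement of the invariant vectors, provided $T_0$ is large.

Hence
$$q_3(\xi,\eta)=q_2(\xi,(1-\Phi)\eta)$$
is positive semidefinite and $w$-invariant, and $\sum_i\beta_i$ is null for it. By (5.7),
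$$|q_3(\xi,\eta)-q_2(\xi,\eta)|\le\frac{8\,\Sigma(\xi)\Sigma(\eta)}{n\kappa D^2}.\tag{5.9}$$
By (a), a vector of $H_{[-\Theta,\Theta]}$ pairs nontrivially with $\beta_i$ only if $i$ is within $15\Theta/\ell$ of $0$. So $q_3$, $q_2$, $q_1$ and the original inner product all agree on $H_{[-\Theta,\Theta]}$.

Let $\mathbb A'$ be the product of the Hausdorff completion of $(\mathbb A_c,q_3)$ with a separable infinite-dimensional Hilbert space. Write $x\mapsto[x]$ for the natural map $\mathbb A_c\to\mathbb A'$, with second coordinate $0$. Let $U$ be the isometry of $\mathbb A'$ induced by $w$, acting trivially on the second factor.

Then $U^n=1$. Indeed, $U^n$ is a translation, and $\kappa$ times its translation vector is the class of $\beta^{(n)}$, which is null.

**Step 5: definition of $Z$.** The map $[\,\cdot\,]$ is isometric on $E_{[-\Theta,\Theta]}$, and its image has infinite codimension. The subspace $E_{[-\Theta,\Theta]}$ also has infinite codimension in $\mathbb A$: use the orthogonal vectors $\nu_i$ of Lemma 3.1(c) for disjoint intervals of length $3$ far to the right. So this restriction extends to a surjective isometry $\iota:\mathbb A\to\mathbb A'$.

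Put $\iota_{k\ell}=U^k\iota w^{-k}$. Then $\iota_s=[\,\cdot\,]$ on $E_{[s-\Theta,s+\Theta]}$. Define
$$Z(s',s)=\iota_{s'}^{-1}\iota_s.$$
Since $Z(0,\ell)w=\iota^{-1}U\iota$ and $\Theta=20L$, properties (Z1) and (Z2) follow.

For the rest of the proof, assume $L/2\le|s-s'|\le0.7T$.

**Step 6: proof of (Z3).** Let $f\in\mathcal F(O(s))$ have gradient $\varphi$. By (L1), $\varphi\in H_{[s-1,s+1]}$. The function $f$ vanishes on every $C_r$, and on $E_I$ whenever $I$ misses $[s-1,s+1]$. By (b), $q_1(\varphi,\cdot)=\langle\varphi,\cdot\rangle$, and so $\Sigma(\varphi)=0$.

The function $f\circ\iota_s^{-1}$ has gradient $[\varphi]$ and vanishes at $[p_s]$. For $x\in W_{s'}$, therefore,
$$(Z(s',s)f)(x)=q_3(\varphi,x-p_s)=\sum_k\big(f(w^{nk}x)-f(w^{nk}p_s)\big)=0.$$

**Step 7: proof of (Z4).** After applying $\iota_s$, the triple becomes $([W_s],[W_{s'}];C')$, where $C'$ is the closed affine span of all $[C_r]$.

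*Condition (S1).* Let $\xi\in\vec W_s$ and $\xi'\in\vec W_{s'}$. By (a) and (d),
$$|q_2(\xi,\xi')|=|q_1(\xi,\xi')|\le2\varepsilon^2|\xi|_s\|\xi'\|.$$
Each $w^i\beta$ lies in $H_{\ge s+10}$, in $H_{\le s-10}$, or in the subspace defining $|\cdot|_s$. So (d) gives $|q_1(\xi,w^i\beta)|\le2|\xi|_s\|\beta\|$. By (a), it follows that $\Sigma(\xi)\le c\Theta\kappa D|\xi|_s$.

Now use (5.8), (5.9) and $\kappa/n=\sigma/T$. For large $T_0$,
$$|q_3(\xi,\xi')|\le(2\varepsilon^2+c\Theta/T)|\xi|_s\|\xi'\|\le\varepsilon|\xi|_s\|\xi'\|.$$
Since $[\,\cdot\,]$ is isometric on $E_{[s-\Theta,s+\Theta]}$, we have $|\xi|_s\le\|P_{C'}[\xi]\|$. Exchanging $s$ and $s'$ completes the proof of (S1).

*Condition (S3).* We may assume $s<s'$. Put $\zeta=p_{s'}-p_s$. Choose $r\in\Lambda\cap[L/2,L]$, and put
$$\zeta'=\zeta-w^{r/\ell}\zeta=(p_{s+r}+p_{s'}-p_{s'+r})-p_s.$$
The bracket lies in $E_{\ge s+L/2-2}$, so $\|\zeta'\|^2\ge LD^2/100$ by (5.5). In $\mathcal H_2$, the vector $\zeta'$ is orthogonal to the invariant vectors. By (a), $q_2(\zeta',\zeta')=q_1(\zeta',\zeta')$. Thus
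$$4\|[\zeta]\|^2\ge q_3(\zeta',\zeta')\ge\tfrac12q_1(\zeta',\zeta')\ge\tfrac14\|\zeta'\|^2,$$
and so $\|[\zeta]\|\ge D\sqrt L/40$.

Next, write $\zeta$ as a sum of increments of $(p_r)$ over consecutive intervals of length $\sigma$, the last possibly shorter. Apply (c) and (5.6) to these increments and their translates by powers of $w^n$. This gives $|q_2(\xi,\zeta)|\le cD\|\xi\|$ for $\xi\in H_I$ with $|I|\le20$. In particular, $\Sigma(\zeta)\le cnD^2$. Then (5.8) and (5.9) give $|q_3(\xi,\zeta)|\le cD\|\xi\|$ for the same $\xi$.

By (S1), the projection of $[\zeta]$ to the sum of the directions of $[W_s]$ and $[W_{s'}]$ therefore has norm at most $cD$. Since $c$ does not depend on $L$, we can choose $L$ so large that
$$d([W_s],[W_{s'}])\ge\tfrac12\|[\zeta]\|\ge2D\ge2M.$$

*Condition (S2).* For $x\in\mathbb A'$, put $e=d(x,[W_s])+d(x,[W_{s'}])$. Then $\|[\zeta]\|\le2e$. So the distances of $x-[p_s]$ from the two directions sum to at most $3e$. Lemma 3.1(d) gives $d(x,C')\le\|x-[p_s]\|\le5e$. ∎

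We apply Proposition 5.1 to one axis in each orbit and translate by $G$. By (Z1), this gives a well-defined equivariant family $Z_v(s',s)$.

## 6. The action of the quotient

### Parallel transport

Suppose that $a,b,c\in\mathcal B$ are pairwise at $d_v$-distance at most $2L$ for every $v$. Call $v$ *active* if $t_v$ is not constant on $\{a,b,c\}$. By (Z2), the isometries $Z_v$ between these values of $t_v$ are supported on
$$S_v:=S_v(t_v(a),16L).$$
The sets $S_v$ miss $\hat a$, $\hat b$ and $\hat c$.

For distinct active $u,v$, the sets $S_u$ and $S_v$ are disjoint. Indeed, some $e\in\{a,b,c\}$ has $t_v(e)\ne t_v(u)$. By (4.1), $|t_u(e)-t_u(v)|\le1$, so $|t_u(a)-t_u(v)|\le2L+1$. Symmetrically, $|t_v(a)-t_v(u)|\le2L+1$. If $x\in S_u$, then (4.1) gives $t_v(x)=t_v(u)$, and so $x\notin S_v$.

By Lemma 3.1(b), we may define
$$\Pi(b,a)=\prod_vZ_v(t_v(b),t_v(a)).\tag{6.1}$$
By (Z1), $\Pi(c,b)\Pi(b,a)=\Pi(c,a)$ for such triples.

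The Rips complex on $\mathcal B$, with edges given by $d(\hat a,\hat b)\le1$, is simply connected, because $X$ is geodesic and $\delta$-hyperbolic. Composing (6.1) along edge paths therefore defines $\Pi(b,a)$ for all $a,b\in\mathcal B$, with
$$\Pi(c,b)\Pi(b,a)=\Pi(c,a),\qquad g\Pi(b,a)g^{-1}=\Pi(gb,ga).$$

Call $(a,b)$ *tame* if $d_v(a,b)\le L+1$ for all $v$. Subdividing $[\hat a,\hat b]$ shows that this extension still satisfies (6.1) for tame pairs. Moving through the base points $(v,r)$ shows that
$$\Pi((v,s'),(v,s))=Z_v(s',s)\quad\text{for all }s,s'.$$

Let $\bar{\mathbb A}$ be the space of families $(p_a)_{a\in\mathcal B}$ in $\mathbb A$ with $p_b=\Pi(b,a)p_a$. Evaluation at any base point identifies $\bar{\mathbb A}$ isometrically with $\mathbb A$. The group $G$ acts isometrically on it by $(g\cdot p)_{ga}=gp_a$.

In the coordinate at $(v,0)$, the element $w_v$ acts as $Z_v(0,\ell_v)w_v$. By (Z1), $w_v^n$ acts trivially. **So $\bar G$ acts on $\bar{\mathbb A}$.** In particular, $p_{\gamma a}=\gamma p_a$ for all $\gamma\in K$.

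### Transport of supports

Call $(a,b)$ *reduced* if $d_v(a,b)\le0.6T_v$ for every $v$.

For all $a,b$, there is $\gamma\in K$ such that $(a,\gamma b)$ is reduced. To see this, minimize $d(\hat a,\gamma\hat b)$ up to an error of $1$. If $d_v(a,\gamma b)>0.6T_v$, then applying one of $w_v^{\pm n}$ would decrease this distance by at least $0.2T_v-O(\delta)$.

An axis is *large* for $(a,b)$ if $d_v(a,b)>L$. The geodesic $[\hat a,\hat b]$ follows each large axis, along segments that overlap in length $O(\delta)$. So there are finitely many large axes, in a natural order $v_1,\dots,v_k$. For $i<j$,
$$t_{v_i}(v_j)=t_{v_i}(b),\qquad t_{v_j}(v_i)=t_{v_j}(a).\tag{6.2}$$
These equalities hold up to $O(\delta)$ by the ordering, and then exactly by (4.1).

For a reduced pair, define the region behind $a$ as seen from $b$:
$$\operatorname{Rear}(a,b)=\begin{cases}O_{v_1}(t_{v_1}(a))&\text{if }k\ge1,\\ \{x:(x|\hat b)_{\hat a}\le100\}&\text{if }k=0\text{ and }d(\hat a,\hat b)\ge2L,\\ \emptyset&\text{otherwise.}\end{cases}$$

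**Lemma 6.1.** Let $(a,b)$ be reduced.

(a) $\Pi(b,a)$ maps $\mathcal F(\operatorname{Rear}(a,b))$ into $\mathcal F(U)$ for some $U$ disjoint from $\operatorname{Rear}(b,a)\cup B(\hat b,1)$.

(b) Suppose that $k\ge1$. If $p,p'\in\bar{\mathbb A}$ satisfy $p_a\in E(\{\hat a\})$ and $p'_b\in E(\{\hat b\})$, then $\|p-p'\|\ge2M$.

*Proof.* **The case $k=0$.** We may assume $d(\hat a,\hat b)\ge2L$. The two rear sets are disjoint, and $B(\hat b,1)\subset\operatorname{Rear}(b,a)$.

No set $S_v$ meets both rear sets. Indeed, if $x\in S_v\cap\operatorname{Rear}(a,b)$, then $[\hat a,x]$ passes within $O(\delta)$ of $\alpha_v$. So some point of $\alpha_v$ projects to $[\hat a,\hat b]$ within $101$ of $\hat a$. If the same happened at $\hat b$, then $\alpha_v$ would follow $[\hat a,\hat b]$ for length at least $2L-203$, and $v$ would be large.

Let $U$ be the union of $\operatorname{Rear}(a,b)$ with the sets $S_v$ that meet it. Split the product (6.1) according to whether $S_v$ meets $\operatorname{Rear}(a,b)$. Lemma 3.1(a) then gives (a).

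**The case $k\ge1$.** We first make an observation.

$(*)$ If $c=(v,s)$, the pair $(c,c')$ is tame, and $t_v(c')=s$, then $\Pi(c',c)$ and its inverse are supported on $O_v(s)$.

Indeed, an active axis $u$ has $u\ne v$ and $t_u(c')\ne t_u(v)$. By (4.1), $|s-t_v(u)|\le1$. So $S_u(t_u(v),18L)\subset O_v(s)$ by (4.2).

Put $s_i=t_{v_i}(a)$, $s_i'=t_{v_i}(b)$, $a_i=(v_i,s_i)$ and $b_i=(v_i,s_i')$. The pairs $(a,a_1)$, $(b_i,a_{i+1})$ and $(b_k,b)$ are tame. For large axes, their coordinates agree by (6.2). For the other axes, use that their locations lie within $O(\delta)$ of $[\hat a,\hat b]$.

Now transport along $a,a_1,b_1,\dots,a_k,b_k,b$.

- By $(*)$, the move to $a_i$ preserves $\mathcal F(O_{v_i}(s_i))$.
- By (Z3), the move from $a_i$ to $b_i$ sends this space into $\mathcal F(S_{v_i}(s_i',3))$.
- For $i<k$, (4.2) and (6.2) give $S_{v_i}(s_i',3)\subset O_{v_{i+1}}(s_{i+1})$.
- By $(*)$, the last move fixes $\mathcal F(S_{v_k}(s_k',3))$ pointwise.

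This proves (a), with $U=S_{v_k}(s_k',3)$.

For (b), consider the subspaces $W_s$ of the axis $v_1$. By $(*)$, $\Pi(a_1,a)$ fixes $\mathcal F(S_{v_1}(s_1,3))$, so it preserves the common zero set $W_{s_1}$. Hence $p_{a_1}\in W_{s_1}$.

The list above also shows that $\Pi(b,b_1)$ sends $\mathcal F(S_{v_1}(s_1',3))$ into $\mathcal F(U)$. Functions in $\mathcal F(U)$ vanish at $p'_b$. Hence $p'_{b_1}\in W_{s_1'}$. Now apply (Z4). ∎

## 7. Localization over the quotient

For nonempty $A\subset\bar X$, let $A^\flat$ be the set of $b\in\mathcal B$ such that the image of $\hat b$ is within $\delta$ of $A$. This set is nonempty and $K$-invariant. Define
$$U(a,A)=\bigcap\{\operatorname{Rear}(a,b):b\in A^\flat,\ (a,b)\text{ reduced}\},$$
$$\bar E(A)=\{p\in\bar{\mathbb A}:\ p_a\in E(X\setminus U(a,A))\text{ for all }a\in\mathcal B\}.$$
Put $\bar E(\emptyset)=\emptyset$. This family is monotone and equivariant. Moreover,
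$$b\in A^\flat\text{ and }p_b\in E(B(\hat b,1))\ \Longrightarrow\ p\in\bar E(A).\tag{7.1}$$
To check the condition at $a$, replace $b$ by a $K$-translate such that $(a,b)$ is reduced, and use Lemma 6.1(a). In particular, $\bar E(A)\ne\emptyset$.

### Verification of (L1)

The normal space of $\bar E(A)$ is the closed span of the gradients of the functions $p\mapsto f(p_a)$, for $f\in\mathcal F(U(a,A))$. Only points $a\notin A^\flat$ contribute, since $\operatorname{Rear}(a,a)=\emptyset$. Replacing $a$ by a $K$-translate does not change this family of functions.

Let $A\cup A'=\bar X$, $a\notin A^\flat$ and $b\notin A'^\flat$. Then $b\in A^\flat$ and $a\in A'^\flat$. We may assume that $(a,b)$ is reduced. Then $U(a,A)\subset\operatorname{Rear}(a,b)$ and $U(b,A')\subset\operatorname{Rear}(b,a)$. Lemma 6.1(a) gives the required orthogonality.

### Verification of (L2)

Let $y_0$ be the midpoint of a geodesic $[x_0,x_0']$ of length $2$ in $\bar X$. Let $A,A'$ be the associated sets in (L2).

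Choose a reduced pair $z,z'\in X$ whose images are within $\delta$ of $x_0,x_0'$. By (G4) and continuity, there is $y\in[z,z']$ with $d(\bar y,y_0)=O(\delta)$.

**Claim.** Let $c\in\mathcal B$. Suppose that $\hat c$ is within $O(\delta)$ of $[z,z']$, and that its image is within $1/10$ of $y_0$. Let $b\in A^\flat$, with $(c,b)$ reduced. Then at least one of the following holds:

($\alpha$) $(z|\hat b)_{\hat c}\ge10L$;

($\beta$) some axis $u$ has $d_u(c,z)\ge10L$ and $d_u(c,b)\ge10L$.

In particular, $d(\hat c,\hat b)\ge2L$.

*Proof.* Both $d_u(c,z)$ and $d_u(c,b)$ are $\lesssim0.6T_u$. So if $d_u(z,b)>0.8T_u$ for some $u$, then ($\beta$) holds.

Otherwise (G4) applies to $[z,\hat b]$. If ($\alpha$) fails, this geodesic passes within $11L$ of $\hat c$. The images of $z$ and $\hat b$ then have Gromov product at most $1/10+11\lambda L+\delta<1/5$ at $y_0$. But that product is $\gtrsim1/2$, by the definition of $A$. ∎

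The same claim holds for $z'$ and $A'$. We distinguish two cases.

**Case 1: some $v$ has $d_v(z,z')\ge L/2$ and $d(y,Y_v)\le2L$.**

Put $s=t_v(z)$, $s'=t_v(z')$ and $c=(v,s)$. By (G1) and (G3), the image of $Y_v$ lies within $1/10$ of $y_0$. So the Claim applies to $c$. We show that $S_v(s,3)\subset U(c,A)$.

Let $b\in A^\flat$, with $(c,b)$ reduced. First, $d_v(c,b)<1/10$. In case ($\alpha$), if this failed, then $[\hat c,\hat b]$ would begin by following $\alpha_v$ for length $\gtrsim1/10$. So would $[\hat c,z]$, contradicting $d_v(c,z)=0$. In case ($\beta$), we have $u\ne v$, and (4.1) gives $t_v(b)=t_v(u)=t_v(z)=s$.

Now let $x\in S_v(s,3)$. If $(c,b)$ has no large axis, then $(x|\hat b)_{\hat c}\le1$, because $[\hat c,x]$ begins by following $\alpha_v$ for length $\gtrsim3$. If instead $u$ is the first large axis, then $u\ne v$, and (4.1) gives $t_v(u)=t_v(b)$. So $x\in S_v(t_v(u),5/2)\subset O_u(t_u(c))$ by (4.2). Either way, $x\in\operatorname{Rear}(c,b)$.

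Thus $p\in\bar E(A)$ implies $p_{(v,s)}\in W_s$. Likewise, $p\in\bar E(A')$ implies $p_{(v,s')}\in W_{s'}$. By (7.1), $\bar E(B(y_0,1))$ contains every $p$ with $p_{(v,r)}\in C_r$ for some $r$. So $(\bar E(A),\bar E(A');\bar E(B(y_0,1)))$ is $2M$-separated by (Z4).

**Case 2: there is no such $v$.**

Put $A_1=\{x\in X:(x|z)_y>50\}$, and define $A_1'$ in the same way using $z'$. We show that $X\setminus A_1\subset U(y,A)$.

Let $b\in A^\flat$, with $(y,b)$ reduced. Then $(z|\hat b)_y\gtrsim2L$. This is clear in case ($\alpha$). In case ($\beta$), we have $d_u(z,z')\ge L/2$, so $d(y,Y_u)>2L$. Both $[y,z]$ and $[y,\hat b]$ pass within $O(\delta)$ of the projection of $y$ to $\alpha_u$, which gives the estimate.

Let $x\notin A_1$. By hyperbolicity, $(x|\hat b)_y\lesssim50$. If $(y,b)$ has no large axis, this gives $x\in\operatorname{Rear}(y,b)$.

Otherwise, let $u$ be the first large axis. If $d(y,Y_u)\le100$, then $[y,\hat b]$, and hence $[y,z]$, would follow $\alpha_u$ for length $\gtrsim L$ within its first $L+101$ units. This would put us in Case 1. So $d(y,Y_u)>100$. If $x\notin O_u(t_u(y))$, then both $[y,x]$ and $[y,\hat b]$ pass within $4$ of the projection of $y$ to $\alpha_u$. This forces $(x|\hat b)_y\ge90$, a contradiction. So again $x\in\operatorname{Rear}(y,b)$.

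In the coordinate at $y$, using (7.1) for the last inclusion, we now have
$$\bar E(A)\subset E(A_1),\qquad\bar E(A')\subset E(A_1'),\qquad\bar E(B(y_0,1))\supset E(B(y,1)).$$
Conditions (S1) and (S2) follow from (L2) for the subsegment of $[z,z']$ of length $2$ centred at $y$.

For (S3), let $t$ be the projection parameter on $[z,z']$, with origin $y$. Then $t\le-49$ on $A_1$ and $t\ge49$ on $A_1'$. Apply Lemma 3.1(c) and (L2) to the four intervals of length $2$ that divide $[-4,4]$. This gives $d(E(A_1),E(A_1'))\ge2M$.

So $\bar E$ defines a localized action of size $2M$.

### Displacements

Given $o$ and $p\in E(\{o\})$, let $\bar p\in\bar{\mathbb A}$ be the family with $\bar p_o=p$. By (7.1), $\bar p\in\bar E(\{\bar o\})$.

If $(o,go)$ has no large axis, then (6.1) shows that $\Pi(o,go)$ is supported away from $go$. So it fixes $gp$, and
$$\|\bar g\bar p-\bar p\|=\|\Pi(o,go)gp-p\|=\|gp-p\|.$$
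This proves Proposition 3.2(i).

For (ii), choose the preimage $g$ so that $(o,go)$ is reduced. If there is a large axis, Lemma 6.1(b) gives displacement at least $2M$. If there is none, the displacement equals $\|gp-p\|$. This is at least $M$, by (L2) applied to a subsegment of $[o,go]$ of length $2$.

This completes the proof of Proposition 3.2, and hence of Theorem A. ∎

## References

[BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).

[BBFS] M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, *Acylindrical actions on projection complexes*, Enseign. Math. 65 (2019).

[CCJJV] P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg, A. Valette, *Groups with the Haagerup property*, Progress in Mathematics 197, Birkhäuser, 2001.

[C1] R. Coulon, *On the geometry of Burnside quotients of torsion free hyperbolic groups*, Internat. J. Algebra Comput. 24 (2014), 251–345; arXiv:1302.6933.

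[C2] R. Coulon, *A criterion for detecting trivial elements of Burnside groups*, arXiv:1211.4267.

[C3] R. Coulon, *Monster groups acting on CAT(0) spaces*, lecture on joint work with V. Guirardel, MSRI, August 2016.

[CS] R. Coulon, M. Steenbock, *Product set growth in Burnside groups*, J. Éc. polytech. Math. 9 (2022), 463–504; arXiv:2102.10885.

[DG] T. Delzant, M. Gromov, *Courbure mésoscopique et théorie de la toute petite simplification*, J. Topol. 1 (2008), 804–836.

[DS] M. Donoso-Echenique, E. Silva, *Free Burnside groups of large odd exponent have cost 1*, arXiv:2608.20472.

[Ha] U. Haagerup, *An example of a non nuclear C\*-algebra which has the metric approximation property*, Invent. Math. 50 (1979).

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[I] S. V. Ivanov, *The free Burnside groups of sufficiently large exponents*, Internat. J. Algebra Comput. 4 (1994), 1–308.

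[Ly] I. G. Lysenok, *Infinite Burnside groups of even exponent*, Izv. Math. 60 (1996), 453–654.

[NA] P. S. Novikov, S. I. Adian, *Infinite periodic groups I, II, III*, Izv. Akad. Nauk SSSR Ser. Mat. 32 (1968).

[O] D. Osajda, *Group cubization*, with an appendix by M. Pichot, Duke Math. J. 167 (2018), 1049–1055.

[Sh] Y. Shalom, *The algebraization of Kazhdan's property (T)*, Proceedings of the ICM, Madrid 2006, Vol. II.
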